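\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Spectral gaps and Strichartz estimates for almost every metric]
{Spectral gaps and lossless Strichartz estimates for almost every metric with hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an even asymptotically hyperbolic manifold, of any dimension, whose trapped set is hyperbolic. We prove that almost every small smooth conformal perturbation of the metric has an essential spectral gap, and that the gap is at least half the classical escape rate. No pressure or pinching condition is assumed. Thus, for almost every metric, Zworski's spectral gap conjecture holds with the size of gap predicted by Jakobson and Naud. Together with the logarithmic-time estimates of Huang and Sogge, this gives Strichartz estimates without loss for almost every negatively curved metric of this kind. The main step is a square root cancellation estimate which holds up to any fixed multiple of the Ehrenfest time.
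\end{abstract}

\maketitle

\section{Introduction}

Our goal is to show that, for almost every metric, high frequency waves leave a hyperbolic trapped set at the classical rate, and to deduce Strichartz estimates with no loss of derivatives.

We begin with the known estimates on short time intervals. Let $(M,g)$ have dimension $d\ge2$, let $\varphi\in C_0^\infty((1/2,2))$, and call $(p,q)$ \emph{admissible} if $d(\frac12-\frac1q)=\frac2p$, $p\ge2$ and $2<q<\infty$. On any compact manifold, Burq, G\'erard and Tzvetkov \cite{BGT} proved that
\begin{equation}\label{short}
\bigl\|e^{-it\Delta_g}\varphi(\sqrt{-\Delta_g}/\la)f\bigr\|_{L^p_tL^q_x(M\times I)}\le C\|f\|_{L^2(M)},\qquad \la\gg1,
\end{equation}
when $|I|=\la^{-1}$. Huang and Sogge \cite{HS} showed that nonpositive curvature allows $|I|=\la^{-1}\log\la$, and Huang, Sogge, Tao and Zhang \cite{HSTZ} extended this to complete manifolds of bounded geometry. This length corresponds to the Ehrenfest time. On an unbounded manifold it is enough to give lossless estimates on $[0,1]$, provided that one can show that waves escape from compact sets on the same time scale \cite{BGH,HSTZ}. That is a question about the resolvent.

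To describe it, let $M$ be connected and \emph{even asymptotically hyperbolic}. This means that $M$ is the interior of a compact manifold with boundary and that $g=x^{-2}(dx^2+g_1(x^2))$ near the boundary $\{x=0\}$, with $g_1$ a smooth family of metrics. The resolvent
\[
R(\la)=\bigl(-\Delta_g-\tfrac{(d-1)^2}4-\la^2\bigr)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}
\]
continues meromorphically from $\Im\la>0$ to $\mathbb C$, and its poles are the resonances. The \emph{essential spectral gap} is the supremum of the $\beta$ for which only finitely many of them lie in $\{\Im\la\ge-\beta\}$.

Let $K_g\subset S^*M$ be the union of the bounded orbits of the geodesic flow. We assume that it is a nonempty hyperbolic set. Hyperbolicity is automatic when the curvature is negative. If $J^u$ is the unstable Jacobian and $\mathcal P(s)$ is the topological pressure of $-s\log J^u$ on $K_g$, then
\[
\gamma(g)=-\mathcal P(1)>0
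\]
is the \emph{classical escape rate}: the covectors which stay near $K_g$ for time $t$ have volume $e^{-\gamma t+o(t)}$ \cite{BR}. In constant curvature $\gamma=d-1-\delta$, where $\delta$ is the dimension of the limit set.

Under the pressure condition $\mathcal P(1/2)<0$ the gap is at least $-\mathcal P(1/2)$; see Ikawa \cite{Ik} and Nonnenmacher and Zworski \cite{NZ}. This bound comes from the triangle inequality. Zworski \cite[Conjecture 3]{Zw17} conjectured that hyperbolicity alone implies a positive gap. For surfaces this is known by work of Bourgain and Dyatlov \cite{BD}, Vacossin \cite{Vac} and Tao \cite{Tao}, which is why the lossless estimates of \cite{HSTZ} are two-dimensional. In higher dimensions the results of this type that we know of concern locally symmetric metrics with restrictions on the limit set \cite{Coh,JZZ,Cun}.

The gaps obtained in these works are far smaller than expected. Square root cancellation would give $\gamma/2$, which is always at least $-\mathcal P(1/2)$. This value was conjectured for hyperbolic surfaces by Jakobson and Naud \cite{JN}; see also \cite{LSZ,FW}. When $d=2$ and $\delta=1/2$ it equals $1/4$, whereas the gap recently obtained by Cohen and Dyatlov \cite{CD} is $1/40$.

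We shall reach $\gamma/2$ for almost every metric, in the following sense. Fix $g_0$ as above and an open set $\mathcal O\Subset M$ containing the projection of $K_{g_0}$. Fix $\psi\in C_0^\infty((-3,3))$ with $0\le\psi\le1$ and $\psi=1$ on $[-2,2]$. For each $k$ let $\{x_{k,j}\}_j$ be a maximal $2^{-k}$-separated subset of $\overline{\mathcal O}$, and put
\begin{equation}\label{model}
g_\omega=e^{2f_\omega}g_0,\qquad f_\omega=\sum_{k\ge k_0}2^{-k^2}\sum_j\omega_{k,j}\psi_{k,j},\qquad \psi_{k,j}=\psi\bigl(2^kd_{g_0}(\cdot\,,x_{k,j})\bigr).
\end{equation}
The $\omega_{k,j}$ are independent with density $\vartheta^2$, where $\vartheta\in C_0^\infty((-1,1))$ is real and $\int\vartheta^2=1$. We regard $\omega$ as a point of the compact product $\Omega$ of copies of $[-1,1]$.

The $k$-th term of $f_\omega$ has $C^m$ norm $O(2^{mk-k^2})$. So the $f_\omega$ form a compact subset of $C_0^\infty(M)$, which shrinks to zero as $k_0\to\infty$. We take $k_0$ so large that each $K_{g_\omega}$ is hyperbolic and projects into $\mathcal O$, and that each $g_\omega$ is negatively curved if $g_0$ is. Note that $g_\omega$ does not depend on the frequency.

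\begin{theorem}\label{gapthm}
Let $(M,g_0)$ be even asymptotically hyperbolic, of dimension $d\ge2$, with nonempty hyperbolic trapped set. Then for almost every $\omega$ the essential spectral gap of $g=g_\omega$ is at least $\gamma(g)/2$. More precisely, for each $0<\beta<\gamma(g)/2$ there are $\la_0$ and $L$ such that, for all $\chi\in C_0^\infty(M)$,
\begin{equation}\label{res}
\|\chi R(\la)\chi\|_{L^2\to L^2}\le C_\chi|\la|^{-1+L\max(0,-\Im\la)}\log|\la|
\end{equation}
if $|\Re\la|\ge\la_0$ and $-\beta\le\Im\la\le1$.
\end{theorem}

The constant $\gamma/2$ cannot be increased in general, since it is the exact gap when the trapped set is a single closed geodesic \cite{GS}. The case of real $\la$ in \eqref{res} supplies what is needed to pass from \eqref{short} to unit time.

\begin{theorem}\label{strthm}
Suppose in addition that $g_0$ has negative sectional curvatures. Then for almost every $\omega$ and all admissible $(p,q)$ with $p>2$,
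\begin{equation}\label{lossless}
\|e^{-it\Delta_{g_\omega}}f\|_{L^p_tL^q_x(M\times[0,1])}\le C\|f\|_{L^2(M)}.
\end{equation}
\end{theorem}

In particular, both conclusions hold for a $C^\infty$-dense set of compactly supported conformal perturbations of $g_0$. Let us also say what is not proved. The theorems give no information about a prescribed metric, such as one of constant curvature, so the conjectures for all metrics are not settled here. Nor do we show that the gap is at most $\gamma/2$.

To prove Theorem \ref{gapthm} we expand the propagator at time $T=L\log\la$, with $L$ large, as a sum over trajectories. Each term has size at most $\la^{O(1)}(J^u)^{-1/2}$. If the terms were orthogonal, the square of the norm would be at most $\la^{O(1)}e^{-\gamma T}$, and for large $L$ the power of $\la$ would not affect the rate.

Two observations make this work. First, suppose that one trajectory crosses a bump $\psi_{k,j}$ and another misses it. The momentum dual to the parameter $\omega_{k,j}$ increases along the first and is constant along the second, so the two terms are orthogonal after averaging in $\omega_{k,j}$. Second, if no bump separates the trajectories, then each is made of long pieces of the other, and there are few ways in which this can happen.

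Keeping only diagonal terms is a familiar heuristic, going back to Berry \cite{Be}, and the exceptional pairs are those studied by Sieber and Richter \cite{SR}. The closest rigorous work known to us is that of Gossart \cite{Go}, who treated flat traces of partially expanding maps with a random roof function up to an Ehrenfest time. Using perturbation parameters as extra variables is an idea of Eswarathasan and Toth \cite{ET}. For other uses of perturbations at high frequency, see \cite{ER,IV,CG}. The bound for a single trajectory and the passage from the propagator to the resolvent are taken from \cite{NZ,Va,DZa}.

The paper has two further sections. Section 2 deduces both theorems from a mean square bound for the propagator, Proposition \ref{mainprop}. Section 3 proves that bound.

\section{Main arguments}

We use the semiclassical calculus of \cite{Zw12,DZw}. Operators act on half-densities, so that $L^2(M)$ does not depend on $\omega$. We fix a quantization with $\Op(1)=I$. Let
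\[
P_\omega=-\tfrac12h^2\Delta_{g_\omega},\qquad p_\omega=\tfrac12|\xi|^2_{g_\omega},\qquad \Phi^t_\omega=\exp(tH_{p_\omega}),\qquad U_\omega(t)=e^{-itP_\omega/h}.
\]
Distances are measured using $g_0$, and $\pi:T^*M\to M$ is the projection. We write $K_\omega$ for the trapped set. The set of $g_\omega$-unit covectors with bounded backward orbit is denoted by $\Gamma^+_\omega$. Both sets depend upper semicontinuously on $\omega$, because escape to infinity is an open condition. By structural stability, $\gamma(g_\omega)$ is continuous in $\omega$; see \cite{FH}.

\medskip
\noindent\textbf{2.1. Microlocal decomposition.}

Fix $\omega^*\in\Omega$ and a small $\e>0$. A star will mark the objects attached to $\omega^*$. We need the hyperbolic dispersion estimate of Nonnenmacher and Zworski \cite[\S5.2 and Proposition 6.3]{NZ}, in the following form.

\begin{lemma}\label{disp}
Let $\e_0>0$ be small enough, and then let $t_0$ be a large enough integer. There are finitely many open sets $W_\nu\Subset T^*M$ covering $K_*$, points $\rho_\nu\in K_*$, numbers $b_\nu>0$ and a neighborhood $\Omega'$ of $\omega^*$ such that
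\begin{equation}\label{press}
\sum_\nu b_\nu^2\le e^{-(\gamma_*-\e)t_0},
\end{equation}
\begin{equation}\label{bowen}
\dist(\Phi^t_\omega\rho,\Phi^t_*\rho_\nu)\le\e_0\quad\text{if }\rho\in W_\nu,\ 0\le t\le t_0,\ \omega\in\Omega',
\end{equation}
and the following holds. Let $A_\nu=\Op(a_\nu)$ with $a_\nu\in C_0^\infty(W_\nu)$ and $0\le a_\nu\le1$, and let $C_0>0$. Then for small $h$, $N\le C_0\log(1/h)$ and $\omega\in\Omega'$,
\begin{equation}\label{hde}
\bigl\|U_\omega(t_0)A_{\nu_N}\cdots U_\omega(t_0)A_{\nu_1}\bigr\|_{L^2\to L^2}\le Ch^{-d}\,b_{\nu_1}\cdots b_{\nu_N}.
\end{equation}
\end{lemma}

Here $b_\nu$ is the largest value of $(J^u_{t_0})^{-1/2}$ at trapped points of $W_\nu$, multiplied by $e^{\e t_0/4}$. So \eqref{press} follows from the definition of $\mathcal P(1)$ by open covers.

This statement differs from that of \cite{NZ} in two inessential ways. First, the subcover there is chosen to approximate $\mathcal P(1/2)$, but the proof of \eqref{hde} does not use that choice. Second, it is stated for one operator. The proof writes the data as a superposition of Lagrangian states and propagates them by the WKB method. The dynamics enters through the invariance of the unstable cones under the finitely many maps $\Phi^{t_0}|_{W_\nu}$, and through lower bounds for their Jacobians on these cones. Both survive $C^1$-small changes of the flow. The remaining constants depend on finitely many derivatives of the metric, which are bounded on $\Omega$. Hence the estimate is uniform near $\omega^*$.

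We take $\e_0$ so small that the $\e_0$-neighborhood of $K_*$ projects into $\mathcal O$. One more smallness condition, depending only on $\omega^*$, appears in Lemma \ref{tube}, where we also ask that $t_0$ be a multiple of a fixed integer $t_1$. Finally we require
\begin{equation}\label{t0}
e^{\e t_0}\ge2d+2 .
\end{equation}

Next we choose the cutoffs. The map $\Phi_*^{-t_0}$ carries compact subsets of $\Gamma^+_*$ uniformly towards $K_*$ under iteration. So $K_*$ is an attractor for this map on $\Gamma^+_*$, and it has a compact neighborhood $Z\subset\Gamma^+_*\cap\bigcup W_\nu$ which is mapped into its own relative interior. Choose $a\in C_0^\infty(\bigcup W_\nu)$ with $0\le a\le1$, $a=1$ near $\Phi_*^{-t_0}(Z)$ and $\supp a\cap\Gamma^+_*\subset Z$. After shrinking $\Omega'$, we have for all $\omega\in\Omega'$
\begin{equation}\label{trap}
a=1\ \text{ near }\ K_\omega\cup\Phi_\omega^{-t_0}(\Gamma^+_\omega\cap\supp a),\qquad |\gamma(g_\omega)-\gamma_*|\le\e .
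\end{equation}
We may also assume that $\Omega'$ is an open box which restricts only finitely many coordinates $\omega_{k,j}$.

Since $T^*M$ has covering dimension $2d$, the cover $\{W_\nu\}$ of $\supp a$ can be shrunk to a cover of order at most $2d+1$. Thus we can write $a=\sum a_\nu$, with $a_\nu$ as in Lemma \ref{disp}, so that
\begin{equation}\label{order}
\text{no point lies in more than $2d+1$ of the sets }\supp a_\nu .
\end{equation}
Set $A=\Op(a)=\sum A_\nu$ and $U_\omega=U_\omega(t_0)$. The key estimate is the following.

\begin{proposition}\label{mainprop}
Fix $L>0$, and let $N=\lceil t_0^{-1}L\log(1/h)\rceil$ and $T=Nt_0$. Then for small $h$,
\begin{equation}\label{main}
\E\bigl[\mathbf 1_{\Omega'}\,\|(U_\omega A)^N\|_{L^2\to L^2}^2\bigr]\le Ch^{-5d}e^{-(\gamma_*-2\e)T}.
\end{equation}
\end{proposition}

We postpone its proof to Section 3 and first show how it yields the theorems.

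\medskip
\noindent\textbf{2.2. Resolvent estimates: Proof of Theorem \ref{gapthm}.}

Take $L=(5d+2)/\e$ and $h=1/n$, $n\in\mathbb N$. By \eqref{main} and Chebyshev's inequality, the set of $\omega\in\Omega'$ for which
\begin{equation}\label{decay}
\|(U_\omega A)^N\|\le e^{-(\gamma_*-3\e)T/2}
\end{equation}
fails has probability $O(h^{-5d}e^{-\e T})=O(n^{-2})$. By the Borel--Cantelli lemma, for almost every $\omega\in\Omega'$ the bound \eqref{decay} holds for all large $n$. Fix such an $\omega$ and drop it from the notation. We claim that \eqref{res} holds with $\beta=\gamma_*/2-2\e$.

This suffices. Indeed, for each $\e=1/m$ finitely many of the boxes $\Omega'$ cover $\Omega$. So we discard only countably many null sets, and \eqref{trap} shows that $\beta\ge\gamma(g_\omega)/2-3\e$.

By symmetry we may assume that $\Re\la>0$. Let $\Re\la\in[n,n+1]$ and $-\beta\le\Im\la\le1$, and set
\[
E=\tfrac12h^2\bigl(\la^2+\tfrac{(d-1)^2}4\bigr),\qquad\sigma=\max(0,-\Im\la).
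\]
Then $|e^{itE/h}|\le Ce^{\sigma t}$ for $0\le t\le T$.

We use Vasy's construction of the resolvent \cite{Va}, together with the outgoing estimates that come with it; see \cite[\S4.2]{DZa} and \cite[Chapters 5 and 6]{DZw}. Given a compact set $M_0\subset M$, there are Fredholm operators $\mathcal L(\la):\mathcal X\to\mathcal Y$ of index zero, acting between semiclassical Sobolev spaces on an extension of $\overline M$, with these properties. Near $M_0$ we have $\mathcal L(\la)=P-E$, and the two spaces are locally $H_h^s$ and $H_h^{s-1}$, where $s\ge2$ is fixed and large. If $\supp\chi\subset M_0$, then $\chi R(\la)\chi=\frac12h^2\chi\mathcal L(\la)^{-1}\chi$. Finally, let $u\in\mathcal X$ and $F=\mathcal L(\la)u$, and let $B$ be a compactly microlocalized pseudodifferential operator supported in $M_0$. Then
\begin{align}
\|Bu\|_{L^2}&\le Ch^{-1}\|F\|_{\mathcal Y}+O(h^\infty)\|u\|_{\mathcal X}&&\text{if }\operatorname{WF}_h(B)\cap\Gamma^+=\emptyset,\label{out1}\\
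\|u\|_{\mathcal X}&\le C\|Bu\|_{L^2}+Ch^{-1}\|F\|_{\mathcal Y}&&\text{if $B$ is elliptic on }K.\label{out2}
\end{align}

Choose $\chi\in C_0^\infty(M)$ equal to one near $\pi\Phi^t(\supp a)$ for all $|t|\le t_0$, and take $M_0\supset\supp\chi$. Let $v=\chi u$. Write $\mathcal R$ for any term whose $L^2$ norm is at most $Ch^{-1}\|F\|_{\mathcal Y}+O(h^\infty)\|u\|_{\mathcal X}$. By Duhamel's formula,
\[
v-e^{it_0E/h}Uv=\frac ih\int_0^{t_0}e^{itE/h}U(t)\bigl(\chi F+[P,\chi]u\bigr)\,dt .
\]
Egorov's theorem gives $AU(t)[P,\chi]=O(h^\infty)$ for $0\le t\le t_0$. Hence $Av=e^{it_0E/h}AUv+\mathcal R$.

The operator $U^{-1}AU(I-A)\chi$ has its wavefront set in $\Phi^{-t_0}(\supp a)\cap\supp(1-a)$. By \eqref{trap} this set misses $\Gamma^+$. So \eqref{out1} gives $AU(I-A)v=\mathcal R$, and
\[
Av=e^{it_0E/h}AU\,Av+\mathcal R .
\]
We iterate this $N$ times. Since $\|A\|\le1+O(h)$ and $(AU)^NA=A(UA)^N$,
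\[
\|Av\|\le Ce^{\sigma T}\|(UA)^N\|\,\|v\|+CNe^{\sigma T}\bigl(h^{-1}\|F\|_{\mathcal Y}+O(h^\infty)\|u\|_{\mathcal X}\bigr).
\]
By \eqref{decay} and $\sigma\le\gamma_*/2-2\e$, the first term on the right is $O(e^{-\e T/2})\|u\|_{\mathcal X}$. We now apply \eqref{out2} with $B=A\chi$ and absorb the terms involving $u$. For large $n$ this gives
\[
\|u\|_{\mathcal X}\le Ch^{-1-L\sigma}\log(1/h)\,\|F\|_{\mathcal Y}.
\]
Thus $\mathcal L(\la)$ is injective, hence invertible, and $\la$ is not a resonance.

We have obtained \eqref{res} as a bound from $H_h^{s-1}$ to $H_h^s$. Since $P-E$ is elliptic for large $|\xi|$, a parametrix reduces the $L^2$ bound to the case of compactly microlocalized data, for which these norms are equivalent. As $M_0$ can be taken arbitrarily large, \eqref{res} follows for every cutoff. \qed

\medskip
\noindent\textbf{2.3. Strichartz estimates: Proof of Theorem \ref{strthm}.}

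Let $g=g_\omega$ satisfy \eqref{res}. By \cite[Lemma 2.1]{HSTZ}, which is based on \cite{BGH} and is proved in every dimension, \eqref{lossless} with $p>2$ is a consequence of the following three facts.
\begin{enumerate}
\item The bound \eqref{lossless} holds for $(1-\chi)e^{-it\Delta_g}f$, where $\chi\in C_0^\infty(M)$ equals one on a large compact set.
\item The bound \eqref{short} holds with $|I|=\la^{-1}\log\la$.
\item For $\chi\in C_0^\infty(M)$,
\[
\bigl\|\chi e^{-it\Delta_g}\varphi(\sqrt{-\Delta_g}/\la)f\bigr\|_{L^2(M\times[0,1])}\le C\la^{-1/2}(\log\la)^{1/2}\|f\|_{L^2},
\]
and the logarithm can be omitted if $\chi$ vanishes near $\pi(K_g)$.
\end{enumerate}
The first is a theorem of Bouclet \cite{Bo}. The second is the theorem of Huang and Sogge \cite{HS} in the form \cite[Theorem 1.4]{HSTZ}, which applies because $g$ has negative curvature and bounded geometry.

The third is where \cite{HSTZ} needs $d=2$. As explained in \cite[\S2.1]{HSTZ}, it follows by \cite[Theorem 7.2]{DZw} from two bounds on the real axis. One is $\|\chi R(\la)\chi\|\le C\la^{-1}\log\la$, which is \eqref{res}. The other is $\|\chi R(\la)\chi\|\le C\la^{-1}$ for $\chi$ vanishing near $\pi(K_g)$. By Datchev and Vasy \cite{DV}, this follows from any polynomial resolvent bound, and hence from \eqref{res}. \qed

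\section{Proof of Proposition \ref{mainprop}}

Only one level of the sum \eqref{model} will be used at a given frequency. Let
\[
k=\bigl\lfloor\tfrac14(\log_2(1/h))^{1/2}\bigr\rfloor,\qquad r=2^{-k},\qquad\eta=2^{-k^2}.
\]
Since $k\approx N^{1/2}$, we have as $h\to0$
\begin{equation}\label{scales}
N^2r\to0,\qquad h^{1/4}+\eta r^{-2}=o(r^2),\qquad\eta r\ge h^{1/8}.
\end{equation}
For small $h$ the box $\Omega'$ does not restrict the coordinates $\omega_{k,j}$. We freeze the coordinates at all other levels, subject to $\omega\in\Omega'$, and from now on $\E$ is the expectation in the level $k$ variables. All constants will be independent of the frozen coordinates, although they may depend on $t_0$ and $L$.

Let $\omega'\in\Omega'$ be obtained by setting the level $k$ variables equal to zero, and write $\Phi^t=\Phi^t_{\omega'}$. Since $\|f_\omega-f_{\omega'}\|_{C^2}\le C\eta r^{-2}$, we have on compact sets
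\begin{equation}\label{flows}
\dist(\Phi^t_\omega\rho,\Phi^t\rho)=o(r^2),\qquad|t|\le t_0 .
\end{equation}

We shall use symbols that are supported in a fixed compact set and satisfy $\partial^\kappa q=O(h^{-|\kappa|/4})$. Take a partition of unity $\{q_\alpha\}$ of this type, with $O(h^{-d/2})$ elements whose supports have diameter at most $h^{1/4}$. We ask that $\sum q_\alpha=1$ on a fixed neighborhood of $\supp a$ and of all the sets $\Phi_\omega^{t_0}(\supp a)$. Let $Q_\alpha=\Op(q_\alpha)$. Also let $\Pi$ be the quantization of a fixed function in $C_0^\infty(T^*M)$ which equals one near $\supp a$. Then $\|\Pi\|_{HS}^2\le Ch^{-d}$ and
\begin{equation}\label{ends}
(U_\omega A)^N=\sum_{\alpha,\alpha'}Q_{\alpha'}(U_\omega A)^NQ_\alpha\Pi+O(h^\infty).
\end{equation}
Fix $\alpha$ and $\alpha'$. For a word $w=(\nu_1,\dots,\nu_N)$ let
\[
Y_w=Q_{\alpha'}\,U_\omega A_{\nu_N}\cdots U_\omega A_{\nu_1}\,Q_\alpha,\qquad b_w=b_{\nu_1}\cdots b_{\nu_N}.
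\]
The number of words is $h^{-O(1)}$, and $\|Y_w\|\le Ch^{-d}b_w$ by \eqref{hde}.

A \emph{$w$-chain} is a sequence $\rho_0,\dots,\rho_N$ in $T^*M$ for which all of the distances
\[
\dist(\rho_0,\supp q_\alpha),\quad\dist(\rho_N,\supp q_{\alpha'}),\quad\dist(\rho_{n-1},\supp a_{\nu_n}),\quad\dist(\Phi^{t_0}\rho_{n-1},\rho_n),
\]
with $1\le n\le N$, are at most $r^2$. Call $w$ \emph{realized} if a $w$-chain exists. In that case choose one, and let
\[
c_w=\{\pi\Phi^t\rho_n:\ 0\le n<N,\ 0\le t\le t_0\}.
\]
By \eqref{bowen}, $c_w\subset\mathcal O$. For realized words we write $w\sim w'$ if each of $c_w$ and $c_{w'}$ lies in the closed $5r$-neighborhood of the other. None of these notions depends on the level $k$ variables.

The proposition rests on the next two lemmas.

\begin{lemma}\label{orth}
Unless $w$ and $w'$ are both realized and $w\sim w'$, we have $\|\E[Y_w^*Y_{w'}]\|=O(h^\infty)$, uniformly in $w$ and $w'$.
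\end{lemma}

\begin{lemma}\label{count}
For small $h$ and each realized $w$, there are at most $(2d+2)^N$ words $w'$ with $w'\sim w$.
\end{lemma}

Assume these for the moment. The operator norm is dominated by the Hilbert--Schmidt norm, so Lemma \ref{orth} gives
\begin{align*}
\E\,\|Q_{\alpha'}(U_\omega A)^NQ_\alpha\Pi\|^2&\le\sum_{w,w'}\operatorname{Tr}\bigl(\Pi^*\,\E[Y_w^*Y_{w'}]\,\Pi\bigr)\\
&\le Ch^{-3d}\sum_{w\sim w'}b_wb_{w'}+O(h^\infty).
\end{align*}
The relation $\sim$ is symmetric and $2b_wb_{w'}\le b_w^2+b_{w'}^2$. Hence, by Lemma \ref{count}, \eqref{t0} and \eqref{press},
\[
\sum_{w\sim w'}b_wb_{w'}\le(2d+2)^N\Bigl(\sum_\nu b_\nu^2\Bigr)^N\le e^{-(\gamma_*-2\e)T}.
\]
The sum in \eqref{ends} has $O(h^{-d})$ terms, so the Cauchy--Schwarz inequality costs a further factor $Ch^{-2d}$. Integrating in the frozen coordinates, we obtain \eqref{main}.

It remains to prove the two lemmas. We first show that the choice of chain does not matter. Note that $p_{\omega'}$ changes by $O(r^2)$ at each step of a chain. So, for all words, every point of a chain has energy within $CNr^2$ of one number $E_\alpha$, which is close to $1/2$.

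\begin{lemma}\label{tube}
If $\e_0$ and $\Omega'$ are small enough, any two $w$-chains $(\rho_n)$ and $(\rho_n')$ satisfy
\[
\dist(\Phi^t\rho_n,\Phi^t\rho'_n)\le CN^2r^2=o(r),\qquad0\le n<N,\quad0\le t\le t_0 .
\]
\end{lemma}

\begin{proof}
This is the usual shadowing argument. Rescale the covectors so that they have energy exactly $E_\alpha$. We obtain two pseudo-orbits on one energy surface, with jumps of size at most $\varrho=CNr^2$, whose initial points and final points are $C\varrho$-close. By \eqref{bowen}, at all times they are $O(\e_0)$-close to each other and to $K_*$.

Let $t_1$ be an integer such that $d\Phi_*^{t_1}$ expands the unstable bundle $E^u$, and contracts the stable bundle $E^s$, by a factor of at least $10$. Recall that $t_1$ divides $t_0$. Extend the splitting continuously to a neighborhood of $K_*$. Through the point of the first pseudo-orbit at time $it_1$ draw a small disc in the energy surface, transverse to the flow, in the direction of $E^u\oplus E^s$. The point of the second pseudo-orbit at that time is the image under $\Phi^{s_i}$ of a point $z_i=(z_i^u,z_i^s)$ of this disc, with $s_i=O(\e_0)$. Put $|z_i|=\max(|z_i^u|,|z_i^s|)$.

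If $\e_0$ and $\Omega'$ are small, the derivative of the Poincar\'e map between consecutive discs is close to $d\Phi_*^{t_1}|_{E^u\oplus E^s}$. Therefore
\[
|z^s_{i+1}|\le\tfrac14|z_i|+C\varrho,\qquad|z^u_i|\le\tfrac14\bigl(|z_i|+|z_{i+1}|\bigr)+C\varrho .
\]
At the first and last times $|z_i|\le C\varrho$. Thus $m=\max_i|z_i|$ satisfies $m\le m/2+C\varrho$, and so $m\le C\varrho$.

Finally, $|s_0|\le C\varrho$ and $|s_{i+1}-s_i|\le C(|z_i|+\varrho)$. Hence $|s_i|\le CN\varrho$ for all $i$, and the lemma follows from \eqref{scales}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{orth}}]
Fix an index $j$, to be chosen below, and fix the other level $k$ variables. We shall treat $\tau=\omega_{k,j}$ as an additional space variable.

Let $\T=\R/4\mathbb Z$. In \eqref{model} replace $\omega_{k,j}$ by a fixed smooth function on $\T$ which equals $\tau$ on $[-1,1]$. Then $P_\omega$ becomes a self-adjoint differential operator on $M\times\T$. The derivatives of its coefficients are bounded on compact sets, uniformly in $k$, $j$ and the fixed variables. Let $\widetilde U$ be its propagator at time $t_0$, which acts as $U_\omega$ for each $\tau$. Define $\widetilde Y_w$ in the same way as $Y_w$, with $\widetilde U$ in place of $U_\omega$. If $\mathcal If=f\otimes\vartheta$, then
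\begin{equation}\label{lift}
\int Y_w^*Y_{w'}\,\vartheta(\tau)^2\,d\tau=(\widetilde Y_w\mathcal I)^*(\widetilde Y_{w'}\mathcal I).
\end{equation}

Let $\theta$ be the variable dual to $\tau$. Along the Hamilton flow $\widetilde\Phi^t$ on $T^*(M\times\T)$, the variable $\tau$ is constant and $(x,\xi)$ moves by $\Phi^t_\omega$. Since $p_\omega=e^{-2f_\omega}p_{g_0}$, where $p_{g_0}=\frac12|\xi|^2_{g_0}$, we also have
\begin{equation}\label{theta}
\dot\theta=-\partial_\tau p_\omega=2\eta\,\psi_{k,j}(x)\,p_\omega\ge0,\qquad|\tau|<1 .
\end{equation}

\emph{Step 1: localization.} Take a partition of unity $\{\widetilde q_\mu\}$ on $T^*(M\times\T)$, in the same symbol class as before, with $h^{-O(1)}$ elements and supports $S_\mu$ of diameter at most $h^{1/4}$. We ask that $\sum\widetilde q_\mu=1$ when $|\theta|\le1$ and $(x,\xi)$ lies in a fixed neighborhood of $\bigcup\supp q_\alpha$. For a set $I$ of indices let $\widetilde Q_I=\sum_{\mu\in I}\Op(\widetilde q_\mu)$. These operators are bounded uniformly in $I$ and $h$.

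By Egorov's theorem for the fixed time $t_0$,
\begin{equation}\label{step}
\Op(\widetilde q_{\mu'})\,\widetilde UA_\nu\Op(\widetilde q_\mu)=O(h^\infty)
\end{equation}
unless $S_\mu$ comes within $h^{1/4}$ of $\supp a_\nu\times T^*\T$ and $\widetilde\Phi^{t_0}(S_\mu)$ comes within $h^{1/4}$ of $S_{\mu'}$. When both conditions hold we write $\mu\to_\nu\mu'$.

Let $I_0$ consist of the $\mu$ for which $S_\mu$ comes within $h^{1/4}$ of $\supp q_\alpha\times\supp\vartheta\times\{\theta=0\}$. Let $I_n$ consist of the $\mu'$ with $\mu\to_{\nu_n}\mu'$ for some $\mu\in I_{n-1}$. On the corresponding sets $S_\mu$ we have $|\theta|\le CN(\eta+h^{1/4})=o(1)$. Put
\[
Z_n=\widetilde UA_{\nu_n}\cdots\widetilde UA_{\nu_1}Q_\alpha\mathcal I,\qquad e_n=\|(I-\widetilde Q_{I_n})Z_n\|.
\]
Since $\vartheta$ is smooth and independent of $h$, we have $e_0=O(h^\infty)$. By \eqref{step},
\[
(I-\widetilde Q_{I_n})\,\widetilde UA_{\nu_n}\widetilde Q_{I_{n-1}}=O(h^\infty).
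\]
Hence $e_n\le C_1e_{n-1}+O(h^\infty)\|Z_{n-1}\|$ and $\|Z_n\|\le C_1^{n+1}$, with a fixed constant $C_1$. As $C_1^N=h^{-O(1)}$, it follows that $e_N=O(h^\infty)$.

Let $I_w$ be the set of $\mu\in I_N$ for which $S_\mu$ comes within $h^{1/4}$ of $\supp q_{\alpha'}\times T^*\T$. We have shown that
\begin{equation}\label{loc}
\widetilde Y_w\mathcal I=Q_{\alpha'}\widetilde Q_{I_w}Z_N+O(h^\infty).
\end{equation}

\emph{Step 2: the final momentum.} Each $\mu\in I_w$ is the end of a path $\mu_0\to_{\nu_1}\cdots\to_{\nu_N}\mu_N=\mu$ with $\mu_0\in I_0$. Choose any points $(\rho_n,\tau_n,\theta_n)\in S_{\mu_n}$. They follow $\widetilde\Phi^{t_0}$ with jumps of size $O(h^{1/4})$. In particular $|\tau_n|<1$ for all $n$. By \eqref{scales} and \eqref{flows}, the sequence $(\rho_n)$ is a $w$-chain.

So if $w$ is not realized, then $I_w$ is empty and $\widetilde Y_w\mathcal I=O(h^\infty)$. By \eqref{lift}, with any choice of $j$, this proves the lemma when one of the two words is not realized.

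If $w$ is realized, let $\omega(n)$ denote $\omega$ with $\omega_{k,j}=\tau_n$. Then \eqref{theta} gives
\begin{equation}\label{total}
\theta_N=2\eta\sum_{n=0}^{N-1}p_{\omega(n)}(\rho_n)\int_0^{t_0}\psi_{k,j}\bigl(\pi\Phi^t_{\omega(n)}\rho_n\bigr)\,dt+O(Nh^{1/4}).
\end{equation}
By Lemma \ref{tube} and \eqref{flows}, the arcs in this formula are uniformly $o(r)$-close to the arcs that make up $c_w$.

\emph{Step 3: choice of $j$.} Suppose that both words are realized but $w\not\sim w'$. After taking adjoints if necessary, there is a point $x\in c_{w'}$ with $\dist(x,c_w)>5r$. Since $x\in\mathcal O$, we can choose $j$ with $\dist(x,x_{k,j})\le r$. Then $\psi_{k,j}=1$ on $B(x,r)$ and $\supp\psi_{k,j}\subset B(x,4r)$.

For the word $w$, every integral in \eqref{total} vanishes. Hence $|\theta|\le CNh^{1/4}$ on $S_\mu$ for all $\mu\in I_w$.

For the word $w'$, one of the arcs passes within $o(r)$ of $x$, and so it spends a time of at least $r/4$ in $B(x,r)$. All the terms of the sum in \eqref{total} are nonnegative. So by \eqref{scales},
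\[
\theta\ge\eta r/8-CNh^{1/4}\ge h^{1/8}/16\quad\text{on }S_\mu,\qquad\mu\in I_{w'} .
\]

Let $\Xi$ be the spectral projection of $hD_\tau$ onto $(-\infty,h^{1/6}]$. It commutes with $Q_{\alpha'}$. Since $Nh^{1/4}\ll h^{1/6}\ll h^{1/8}$, \eqref{loc} yields
\[
(I-\Xi)\widetilde Y_w\mathcal I=O(h^\infty),\qquad\Xi\,\widetilde Y_{w'}\mathcal I=O(h^\infty).
\]
Thus \eqref{lift} is $O(h^\infty)$, uniformly in the remaining level $k$ variables. Integrating in those variables finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{count}}]
Let $\Lambda\ge1$ be such that $\Phi^t$ has Lipschitz constant at most $e^{\Lambda(1+|t|)}$ on $\{|\xi|\le2\}$. Put $\ell=\lfloor k/(10\Lambda t_0)\rfloor$, so that $e^{\Lambda\ell t_0}\le r^{-1/4}$. We divide $w'$ into blocks of at most $\ell$ letters and count the possibilities for one block.

Fix $s_0\in(0,1)$, small compared with the injectivity radius. Cut $c_w$ into at most $CN$ geodesic arcs of duration at most $s_0$. To each arc attach its initial covector $\zeta$, rescaled to have energy $E_\alpha$.

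Let $w'\sim w$, let $(\rho'_n)$ be the chain chosen for $w'$, and suppose that the block begins with the letter $\nu'_{m+1}$. The curve $\pi\Phi^t\rho'_m$, $0\le t\le s_0$, lies within $5r$ of $c_w$. Consequently one of the arcs is within $5r$ of this curve for a set of times of measure at least $c/N$. So there are two points $x_1,x_2$ on the curve, at distance at least $c'/N$ from each other, which lie within $5r$ of points $y_1,y_2$ of a single arc.

The vectors $\exp_{x_1}^{-1}x_2$ and $\exp_{y_1}^{-1}y_2$ differ by $O(r)$. Their directions therefore differ by $O(Nr)$. The energy of $\rho'_m$ is $E_\alpha+O(Nr^2)$. It follows that
\[
\dist\bigl(\rho'_m,\Phi^s(\pm\zeta)\bigr)\le CNr
\]
for one of the covectors $\zeta$, one choice of sign, and some $|s|\le C$. Propagating this through the block, we find that
\begin{equation}\label{follow}
\dist\bigl(\rho'_{m+n},\Phi^{s+nt_0}(\pm\zeta)\bigr)\le Cr^{-1/4}(Nr+\ell r^2)=o(1)
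\end{equation}
for all $0\le n<\ell$ with $m+n<N$.

By \eqref{order} and compactness, there is a $\kappa>0$ such that every ball of radius $\kappa$ meets at most $2d+1$ of the sets $\supp a_\nu$. Round $s$ to a point $s'$ of a fixed grid. Since this is a shift along the orbit, it moves each of the points $\Phi^{s+nt_0}(\pm\zeta)$ by at most $C|s-s'|$, whatever the value of $n$. We choose the grid so fine that this is less than $\kappa/2$.

By \eqref{follow}, the support of $a_{\nu'_{m+n+1}}$ then meets the ball of radius $\kappa$ about $\Phi^{s'+nt_0}(\pm\zeta)$. So, once $\zeta$, the sign and $s'$ are known, there are at most $2d+1$ choices for each letter of the block. There are at most $CN$ choices for these three data.

Altogether, the number of words $w'\sim w$ is at most
\[
(CN)^{N/\ell+1}(2d+1)^N=e^{O(N^{1/2}\log N)}(2d+1)^N,
\]
because $\ell\approx N^{1/2}$. For small $h$ this is less than $(2d+2)^N$.
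\end{proof}

This completes the proof of Proposition \ref{mainprop}, and with it the proofs of Theorems \ref{gapthm} and \ref{strthm}.

\end{document}
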